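\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{remark}\newtheorem{remark}{Remark}}
\newcommand{\e}{\epsilon}
\newcommand{\ld}{\lambda}
\newcommand{\sm}{\setminus}
\newcommand{\sse}{\subseteq}
\newcommand{\es}{\emptyset}
\newcommand{\C}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\operatorname{E}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\opt}{\mathsf{Opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\mlp}{\ensuremath{\mathsf{MLP}}}
\newcommand{\kmlp}{\ensuremath{k\text{-}\mathsf{MLP}}}
\newcommand{\din}{\delta^{\mathrm{in}}}
\newcommand{\dout}{\delta^{\mathrm{out}}}

\title{Budgeted Trees versus Rooted Walks and\\
Improved Approximations for Minimum-Latency Problems}
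\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dezfuli, Friggstad, Post, and Swamy showed how to compute combinatorially a rooted tree
whose prize-collecting cost is no larger than that of any collection of rooted walks. We
strengthen their theorem for undirected graphs in two ways. First, we obtain the same
guarantee with a primal-dual algorithm that runs in $O(n^2\log n)$ time instead of
$O(n^3)$. Second, we replace the prize-collecting objective by a hard budget: for any fixed
$\e>0$ and any $L$, we find a single rooted tree of cost at most $(1+\e)L$ that collects at
least as much reward as every collection of rooted walks of total cost at most $L$.

We use the budgeted theorem to improve the best known approximation factors for two routing
problems in general metrics. For the single-depot \emph{$k$-vehicle minimum-latency
problem}, we obtain a combinatorial $5.362$-approximation; the previous factor was $7.183$.
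For the classical single-vehicle \emph{minimum-latency problem}, we obtain a
$3.485$-approximation. To our knowledge, this is the first improvement on the factor
$3.591\ldots$ proved by Chaudhuri, Godfrey, Rao, and Talwar in 2003.
\end{abstract}

\section{Introduction}\label{intro}

Many approximation algorithms for vehicle routing compute trees and then convert them into
routes. Their quality depends on how well the trees compare with the routes of an optimal
solution. A prominent example is the \emph{minimum-latency problem} (\mlp). We are given a
metric on a root $r$ and a set of clients, and we want a path from $r$ through all clients
that minimizes the sum of the client \emph{latencies}, that is, the times at which the
clients are reached. In the $k$-vehicle version (\kmlp), the clients are shared among $k$
paths that start at $r$.

Blum et al.~\cite{BC94} gave the first constant-factor approximation for \mlp\ by
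concatenating tours of growing length. Goemans and Kleinberg~\cite{GK98} reduced the loss
from concatenation to $\mu^*\approx3.591$, the solution of $\mu\ln\mu=\mu+1$. Chaudhuri et
al.~\cite{CGRT03} removed all other losses by finding trees that are as good as the best
paths. Their factor $\mu^*$ has remained the best known for general metrics, although much
more is known for special ones~\cite{AB10,Sitters21,SD26}. For \kmlp, Post and
Swamy~\cite{PS15} improved the factor $8.497$ of~\cite{FHR07,CGRT03} to $2\mu^*<7.183$.

The key tool in~\cite{PS15} concerns the \emph{prize-collecting walks} problem. Given edge
costs $c$ and node rewards $\pi$, this problem asks for a collection of $r$-rooted walks
that minimizes the total cost of the walks plus the total reward of the unvisited nodes.
Post and Swamy rounded an LP-relaxation, with optimal value $\OPT$, to a rooted tree $T$
satisfying
\begin{equation}\label{pc}
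c(T)+\pi\bigl(V\sm V(T)\bigr)\le\OPT.
\end{equation}
The main theorem of Dezfuli, Friggstad, Post, and Swamy~\cite{DFPS21} attains \eqref{pc}
combinatorially, even in digraphs; a direct implementation takes $O(n^3)$ time on $n$ nodes.
To handle a length budget, both papers search over a Lagrangian multiplier. This produces a
distribution over two trees that meets the budget only in expectation.

\paragraph{Our contributions and related work.}
Our main result (Theorem~\ref{main}) strengthens the theorem of~\cite{DFPS21} for undirected
graphs, which is the setting of all the applications in that paper. We attain \eqref{pc} in
$O(n^2\log n)$ time. More importantly, given a budget $L$ and a fixed $\e>0$, we find in
polynomial time a \emph{single} rooted tree $T$ with
\[
c(T)\le(1+\e)L\qquad\text{and}\qquad
\pi\bigl(V(T)\bigr)\ \ge\ \max\Bigl\{\pi\Bigl(\bigcup_{P\in\C}V(P)\Bigr):
\sum_{P\in\C}c(P)\le L\Bigr\},
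\]
where $\C$ ranges over all collections of rooted walks. The factor $1+\e$ is needed unless
$\mathit{P}=\mathit{NP}$, because on a star the statement with $\e=0$ solves the knapsack
problem.

The closest earlier result is that of Chaudhuri et al.~\cite{CGRT03}, who proved such a
guarantee against \emph{one} path. They guess the end of the path, which is not possible for
an unbounded number of walks. We use the moat-growing method of Goemans and
Williamson~\cite{GW95}, and let the moat of the root grow throughout (growth around the root
appears already in~\cite{JMP00}). The new observation is that this moat accounts for the
free ends of all walks at once. To meet the budget, we follow Garg~\cite{Garg96,Garg05} in
moving between the trees found at a threshold multiplier, and Arora and
Karakostas~\cite{AK06} in guessing a few nodes of the optimum.

A hard budget helps in latency problems because the delay caused by a tour is its length
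\emph{times} the number of waiting clients, and separate bounds on two expectations do not
control such a product. We give two applications in Section~\ref{apps}.
\begin{enumerate}[label=$\bullet$,leftmargin=*,itemsep=0.5ex]
\item For \kmlp, we obtain a combinatorial $5.362$-approximation (Theorem~\ref{kthm}). Post
and Swamy cut a doubled tree into $k$ pieces of equal length. We cut it at random into
pieces of equal \emph{regret}, a measure used for splitting paths
in~\cite{BCKLMM07,FS14}. We also modify the edge costs so that the tree pays in advance for
joining the pieces to the root.

\item For \mlp, we obtain a $3.485$-approximation (Theorem~\ref{mthm}). In the standard
scheme, every tour imitates a whole prefix of the optimal route. We let every other tour
omit the beginning of its prefix. A client can be lost in this way only if its fractional
visit is spread over a long time. Such a client has had several independent chances to be
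picked up earlier, and this pays for the loss. Our LP extends the configuration LPs
of~\cite{CS16,PS15} from prefixes to intervals, and we use randomly shifted blocks of time
scales as in the work of Sitters~\cite{Sitters21}.
\end{enumerate}
Both algorithms are deterministic. Their running times are polynomials of very high degree,
and we report no experiments; Remark~\ref{fast} gives a much faster $5.971$-approximation
for \kmlp. We do not improve the result of~\cite{DFPS21} for digraphs, or the best known
approximation factor for orienteering.

\section{LP-relaxation for the prize-collecting-walks problem}\label{lps}

Let $G=(V,E)$ be a connected undirected graph on $n$ nodes, with root $r$, rational edge
costs $c\ge0$, and rational node rewards $\pi\ge0$. A rooted tree contains $r$, and a rooted
walk starts at $r$. The cost of a walk counts edges with multiplicity. For a tree $T$, we
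write $\pi(T)$ for $\pi(V(T))$ and $V\sm T$ for $V\sm V(T)$.

Replace each edge by two opposite arcs of the same cost. The relaxation
of~\cite{PS15,DFPS21} is
\begin{alignat}{3}
\min\quad&\sum_a c_ax_a+\sum_{v\ne r}\pi_vp_v\tag{P}\label{P}\\
\text{s.t.}\quad& x\bigl(\din(S)\bigr)+p_v\ge1&&\forall S\sse V\sm\{r\},\ v\in S\notag\\
& x\bigl(\din(v)\bigr)\ge x\bigl(\dout(v)\bigr)\qquad&&\forall v\ne r\notag\\
& x,p\ge0.\notag
\end{alignat}
Let $\OPT$ be its optimal value. Every collection of rooted walks gives a feasible solution,
in which $x_a$ counts the traversals of arc $a$ and $p_v$ indicates that $v$ is not visited.

\section{A combinatorial algorithm}\label{comb}

The basic algorithm has a growth phase and a pruning phase. We allow ties to be broken
arbitrarily, because the budgeted algorithm will compare different executions.

\paragraph{Growth.}
Every node has a \emph{cap} $b_v\in[0,\infty]$. Nodes with infinite cap are called
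\emph{anchors}, and $r$ is always an anchor. We maintain a forest $F$ and values $y_S\ge0$
for $S\sse V$, starting from $F=\es$ and $y=0$. The \emph{load} of an edge $e$ is
$\sum_{S:e\in\delta(S)}y_S$, and $e$ is \emph{tight} if its load equals $c_e$. The
\emph{slack} of $X\sse V$ is
\[
\sigma(X)=b(X)-\sum_{S\sse X}y_S .
\]
A \emph{run} is a finite sequence of steps of the following two kinds, which stops as soon as
$F$ is a spanning tree.
\begin{enumerate}[label=$\bullet$,leftmargin=*,noitemsep]
\item \emph{Merge:} add to $F$ a tight edge that joins two components of $F$.
\item \emph{Grow:} raise $y_S$ at unit rate, for a positive amount of time, for all
components $S$ of $F$ with positive slack. No load may exceed the cost of its edge, and no
component may reach negative slack.
\end{enumerate}
The \emph{standard run} merges whenever it can, using a fixed order on the edges, and
otherwise grows for as long as it can. It has $O(n)$ steps.

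Let $\Lc$ be the laminar family consisting of the singletons and the support of $y$. Each
member of $\Lc$ has nonnegative slack. Any set $X$ is the disjoint union of the maximal
members of $\Lc$ inside it, and $\sigma(X)$ is the sum of their slacks. So $\sigma\ge0$ at
all times. Call $X$ \emph{exhausted} if $\sigma(X)=0$ at the end of the run. Since $\sigma$
is nonnegative and submodular, a union of exhausted sets is exhausted. Call a rooted tree $T$
\emph{closed} if $V\sm T$ is exhausted. A closed tree contains all anchors.

\paragraph{Pruning.}
A spanning tree is \emph{compatible} with $y$ if its edges are tight and every member of
$\Lc$ induces a connected subgraph of it. The tree built by the run is compatible. Let $F$ be
any compatible tree, rooted at $r$, and let $F_v$ consist of $v$ and its descendants. For
$Z\sse V$, let $T(F,Z)$ be the tree obtained from $F$ by deleting every exhausted set $F_v$
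that is disjoint from $Z$.

\paragraph{Analysis.}
Our main result is the following.

\begin{theorem}\label{main}
Let $(G,c,\pi,r)$ be an undirected instance.
\begin{enumerate}[(a),noitemsep]
\item In $O(n^2\log n)$ time, we can find a rooted tree $T$ with
$c(T)+\pi(V\sm T)\le\OPT$.
\item Let $L\ge0$ and $\e\in(0,1]$, and let $\Pi^*$ be the largest reward of a collection of
rooted walks of total cost at most $L$. In time $n^{O(1/\e^2)}$ times a polynomial in the
input size, we can combinatorially find a rooted tree $T$ with $c(T)\le(1+\e)L$ and
$\pi(T)\ge\Pi^*$.
\end{enumerate}
\end{theorem}

Let $Y=\sum_{S:r\notin S}y_S$. Lemma~\ref{lower} shows that $2Y$ is a lower bound for walks,
and Lemmas~\ref{minimal} and~\ref{upper} show that $2Y$ pays for the pruned tree. This gives
part (a). We prove part (b) in Section~\ref{budget}.

\begin{lemma}\label{lower}
Every feasible solution $(x,p)$ to \eqref{P} satisfies
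$2Y\le\sum_ac_ax_a+2\sum_{v\ne r}b_vp_v$, where $\infty\cdot0=0$.
\end{lemma}

\begin{proof}
Define
\[
\mu_v=\sum_{S:\,r\in S,\ v\notin S}y_S-\sum_{S:\,r\notin S,\ v\in S}y_S .
\]
The component of $r$ is always raised. So the first sum is the time at which $v$ joins this
component, and the second sum is at most this time. Hence $\mu_v\ge0$, and $\mu_r=0$. Every
arc $(u,v)$ satisfies
\[
c_{uv}\ \ge\ \sum_{S:\,uv\in\delta(S)}y_S\ \ge\
2\sum_{S:\,r\notin S,\ (u,v)\in\din(S)}y_S+\mu_v-\mu_u .
\]
Indeed, the coefficient of $y_S$ on the right is $0$ if $uv\notin\delta(S)$, and is $\pm1$
otherwise. Multiply by $x_{(u,v)}$ and sum. The $\mu$-terms contribute
$\sum_v\mu_v\bigl(x(\din(v))-x(\dout(v))\bigr)\ge0$, so
\[
\sum_ac_ax_a\ \ge\ 2\sum_{S:\,r\notin S}y_S\,x\bigl(\din(S)\bigr)
\ \ge\ 2Y-2\sum_{S:\,r\notin S}y_S\min_{v\in S}p_v .
\]
Let $X_\theta=\{v\ne r:p_v>\theta\}$. Since $\sigma(X_\theta)\ge0$, the last sum is
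$\int_0^\infty\sum_{S\sse X_\theta}y_S\,d\theta\le\int_0^\infty b(X_\theta)\,d\theta
=\sum_{v\ne r}b_vp_v$.
\end{proof}

\begin{lemma}\label{minimal}
The tree $T(F,Z)$ is closed and contains $Z$. It is contained in every closed rooted subtree
of $F$ that contains $Z$.
\end{lemma}

\begin{proof}
The deleted nodes form a union of exhausted sets that avoid $Z$, which proves the first
claim. Let $T'\sse F$ be closed and contain $Z$. Then $V\sm T'$ is a disjoint union of sets
$F_v$ that hang from $T'$. A member of $\Lc$ that avoids $T'$ is connected in $F$, so it lies
in one of these sets. Their slacks therefore sum to $\sigma(V\sm T')=0$. Thus each of them is
exhausted, and is deleted in forming $T(F,Z)$.
\end{proof}

\begin{lemma}\label{upper}
Let $T=T(F,Z)$. If $Z=\es$, then $c(T)+2b(V\sm T)\le2Y$. If every non-anchor is joined to an
anchor by an edge of cost at most $\Delta$, then $c(T)+2b(V\sm T)\le2Y+|Z|\Delta$ for every
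$Z$.
\end{lemma}

\begin{proof}
Fix a time $\tau$ in the interior of a growth step. Consider the maximal sets among the
singletons and the sets raised so far. They partition $V$ and belong to $\Lc$. Call such a
set \emph{active} if it is being raised at time $\tau$. The set containing $r$ is active. The
inactive sets partition the components of zero slack, so they are exhausted. Each set of the
partition meets $T$ in a subtree or not at all, so contracting these sets turns $T$ into a
tree $H$.

We claim that every inactive leaf $S$ of $H$ meets $Z$. Let $uv$, with $v\in S$, be the only
edge of $T$ in $\delta(S)$. Then $u$ is the parent of $v$, and $F_v\cap V(T)\sse S$. Also
$S\sse F_v$, because $S$ is connected in $F$ and avoids $u$. So $F_v$ is the union of $S$ and
some deleted sets, and is exhausted. Since it was not deleted, it contains a node of $Z$.
This node lies in $T$, hence in $S$.

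It follows that if $H$ has $\alpha$ active nodes, then their degrees sum to at most
$2(\alpha-1)+|Z|$. Under the assumption on $\Delta$, we may drop the term $|Z|$ when
$\tau>\Delta$. Indeed, an edge between a node and an anchor in a different component has load
at least $\tau$, so every component then contains an anchor and no set is inactive. The edges
of $T$ are tight, so integrating over $\tau$ gives
\[
c(T)=\sum_Sy_S\,|\delta(S)\cap T|\ \le\ 2\sum_{S:\,r\notin S,\ S\cap V(T)\ne\es}y_S+|Z|\Delta,
\]
where the last term is absent if $Z=\es$. Finally, $b(V\sm T)=\sum_{S\sse V\sm T}y_S$ because
$T$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Set $b_v=\pi_v/2$ for $v\ne r$, perform a run, and return $T=T(F,\es)$. By
Lemmas~\ref{upper} and~\ref{lower}, $c(T)+\pi(V\sm T)\le2Y\le\OPT$. The priority-queue
implementation of moat growing in~\cite{GW95} performs a run in $O(n^2\log n)$ time. Pruning
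takes $O(n^2)$ time, since $|\Lc|<2n$ and a member of $\Lc$ lies in $F_v$ exactly when its
topmost node does.
\end{proof}

\subsection{Meeting a hard budget}\label{budget}

The cases $L=0$ and $\pi=0$ are trivial, so we exclude them. We pass to the shortest-path
metric of $G$. A tree in this metric expands to a tree in $G$ of no larger cost and no
smaller reward. Set
\[
\Delta=\e^2L/32,\qquad L'=L+4\Delta .
\]
Let $\C^*$ be a collection of cost at most $L$ and reward $\Pi^*$. Follow each of its walks,
and mark a node whenever the distance travelled since the last mark (or since $r$) exceeds
$\Delta$. Let $A$ consist of $r$ and the marked nodes. Then $|A|\le1+32/\e^2$, and every node
of $\C^*$ is within distance $\Delta$ of $A$. The algorithm tries all sets $A$ of at most
this size and keeps the best tree of cost at most $(1+\e)L$, so we may assume that $A$ is
known. We delete all nodes at distance more than $\Delta$ from $A$.

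For $\ld\ge0$, let $b_v=\infty$ for $v\in A$, and $b_v=\ld\pi_v/2$ otherwise. Let $T_\ld$ be
the tree $T(F,\es)$ from the standard run with these caps. Applying Lemma~\ref{lower} to
$\C^*$ gives $2Y\le L+\ld(\pi(V)-\Pi^*)$. By Lemma~\ref{upper}, every tree $T=T(F,Z)$ with
$F$ compatible and $|Z|\le4$ therefore satisfies
\begin{equation}\label{good}
c(T)-L'\ \le\ \ld\bigl(\pi(T)-\Pi^*\bigr).
\end{equation}
In particular, $c(T_0)\le L'$. Applying Lemma~\ref{lower} to the walks $(r,v)$, $v\in V$,
gives $2Y\le\sum_vc_{rv}$. So $T_{\bar\ld}$ contains all nodes of positive reward, where
$\bar\ld=1+\sum_vc_{rv}/\pi_{\min}$ and $\pi_{\min}$ is the smallest positive reward. If
$c(T_{\bar\ld})\le L'$, we return this tree. Assume from now on that $c(T_{\bar\ld})>L'$.

We first find one vector $y$ that supports both a tree of cost at most $L'$ and a tree of
cost more than $L'$ (Lemmas~\ref{unique} and~\ref{threshold}). We then join these two trees
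by a sequence of simple changes (Lemma~\ref{chain}), and carry out one of the changes
partially (Lemma~\ref{interp}).

\begin{lemma}\label{unique}
All runs with the same caps produce the same vector $y$.
\end{lemma}

\begin{proof}
Consider any moment of a growth step other than its end, and let $G_y$ be the graph of
currently tight edges. No tight edge leaves a raised set, so each raised set is a component
of $G_y$, and it has positive slack. Conversely, a component of $G_y$ is a union of
components of $F$, and its slack is the sum of their slacks. If this is positive, then one of
them is raised, and so equals the whole component. Thus the raised sets are determined by the
current $y$. As $y$ is piecewise linear in time, two runs agree for as long as both continue.
A run can grow only while $G_y$ is disconnected, and can stop only when $G_y$ is connected.
So both runs stop at the same time.
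\end{proof}

\begin{lemma}\label{threshold}
In polynomial time, we can find a value $\ld^*$, trees $F^-,F^+$ that are compatible with the
vector $y$ for $\ld^*$, and closed rooted trees $T^-\sse F^-$ and $T^+\sse F^+$ that satisfy
\eqref{good} for $\ld^*$ and have $c(T^-)\le L'<c(T^+)$.
\end{lemma}

\begin{proof}
The computation of $T_\ld$ is controlled by sign tests on affine functions of $\ld$. The
duration of a growth step is an integer combination of costs, caps, and earlier durations,
with coefficients of size $O(n)$, possibly divided by $2$. There are $O(n)$ steps. So we can
compute an integer $Q$ of polynomial bit length such that the zero of every nonconstant test
function is a fraction with denominator at most $Q$.

By bisection on $[0,\bar\ld]$, find $\ld^-<\ld^+<\ld^-+1/Q^2$ with
$c(T_{\ld^-})\le L'<c(T_{\ld^+})$. The interval $[\ld^-,\ld^+]$ contains at most one fraction
with denominator at most $Q$. It contains at least one, because the two outputs differ. Let
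$\ld^*$ be this fraction, which can be found using continued fractions. Let $F^\pm$ and
$T^\pm$ be the spanning trees and pruned trees computed for $\ld^\pm$.

If $\ld^-\ne\ld^*$, then all tests have the same outcomes throughout $[\ld^-,\ld^*)$. Let
$\ld$ increase to $\ld^*$, and drop the growth steps whose duration tends to $0$. The limit
is a run for $\ld^*$. Indeed, tightness and feasibility are preserved by continuity, a raised
component has slack at least the duration of its step, and a component that is not raised has
slack $0$. This run builds $F^-$. By continuity, $T^-$ is still closed and still satisfies
\eqref{good}. The same reasoning applies to $F^+$ and $T^+$. By Lemma~\ref{unique}, the two
runs for $\ld^*$ produce the same $y$.
\end{proof}

\begin{lemma}\label{chain}
In polynomial time, we can find a sequence of rooted trees from $T^-$ to $T^+$, all
containing $A$ and satisfying \eqref{good} for $\ld^*$, in which any two consecutive trees
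either have the same node-set or one is a subtree of the other.
\end{lemma}

\begin{proof}
Give each tight edge a weight equal to the number of members of $\Lc$ that contain both its
ends. A spanning tree has at most $|S|-1$ edges inside $S$, with equality exactly when $S$ is
connected in it. So the compatible trees are the maximum-weight spanning trees of the graph
of tight edges. Hence we can move from $F^-$ to $F^+$ through compatible trees by fewer than
$n$ exchanges of single edges.

Consider one exchange $F'=F-e+f$, and let $Z$ consist of the ends of $e$ and $f$. The tree
$T(F,Z)$ contains the path in $F$ between the ends of $f$, and this path contains $e$. So
$T(F,Z)-e+f$ is a closed rooted subtree of $F'$ that contains $Z$. By Lemma~\ref{minimal} and
symmetry, $T(F,Z)$ and $T(F',Z)$ have the same node-set. For this exchange, we list the trees
\[
T(F,\es),\quad T(F,Z),\quad T(F',Z),\quad T(F',\es).
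\]
Concatenate these lists. Put $T^-,T(F^-,\es)$ in front and $T(F^+,\es),T^+$ at the end.
Lemma~\ref{minimal} gives the required inclusions.
\end{proof}

\begin{lemma}\label{interp}
Let $T_1\sse T_2$ be rooted trees with $D=c(T_2)-c(T_1)>0$, such that every node of $T_2$ is
within distance $\Delta$ of $T_1$. Given $\theta\in[0,1]$ and $h>0$, we can efficiently find
a rooted tree with reward at least $(1-\theta)\pi(T_1)+\theta\pi(T_2)$ and cost at most
$c(T_1)+\theta D+2h+(\theta D/h+2)\Delta$.
\end{lemma}

\begin{proof}
Contract $T_1$ into the root of $T_2$, and let the weight of every other node be the cost of
its parent edge. We partition these nodes into groups. While the remaining weight is at least
$h$, take a lowest node $v$ whose remaining proper descendants have weight at least $h$. A
\emph{branch} of $v$ consists of a child of $v$ and the remaining descendants of this child.
\begin{enumerate}[label=$\bullet$,leftmargin=*,noitemsep]
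\item If some branch has weight at least $h$, remove it as a group. Its internal edges cost
less than $h$, and its top node can be joined to $T_1$ at cost at most $\Delta$.
\item Otherwise, remove as a group a minimal set of branches of total weight at least $h$.
This weight is less than $2h$. The group can be joined to $T_1$ using its parent edges and a
connection from $v$ of cost at most $\Delta$.
\end{enumerate}
The leftover nodes form one more group, which is joined to $T_1$ by its parent edges. Thus
all groups but one have weight at least $h$, and a group of weight $w$ can be joined to $T_1$
at cost at most $\min\{w,2h\}+\Delta$.

Sort the groups by nonincreasing ratio of reward to weight, with a group of weight $0$ first.
Join to $T_1$ the shortest prefix of weight at least $\theta D$, and take a spanning tree of
the result. The prefix has at least a $\theta$-fraction of the reward of all groups. The
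groups before its last one have total weight less than $\theta D$, so there are at most
$\theta D/h+1$ of them. The last group costs at most $2h+\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Take consecutive trees $T_1,T_2$ in the sequence of Lemma~\ref{chain} with
$c(T_1)\le L'<c(T_2)$. Inequality \eqref{good} for $T_2$ shows that $\ld^*>0$ and
$\pi(T_2)>\Pi^*$. If the two trees have the same node-set, we return $T_1$.

Otherwise $T_1\sse T_2$. Choose $\theta$ so that $(1-\theta)c(T_1)+\theta c(T_2)=L'$. The
same convex combination of \eqref{good} gives $(1-\theta)\pi(T_1)+\theta\pi(T_2)\ge\Pi^*$.
Apply Lemma~\ref{interp} with $h=\e L/4$. Since $\theta D\le L'\le2L$, we obtain a tree of
reward at least $\Pi^*$ and cost at most
\[
L'+2h+(2L/h+2)\Delta=L+\frac{\e L}2+\frac{\e L}4+6\Delta\le(1+\e)L.\qedhere
\]
\end{proof}

\section{Applications}\label{apps}

In this section, $c$ is a metric, $n$ is the number of clients, $d_v=c_{rv}$, and $\opt$ is
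the optimal total latency. We may assume that $d_v>0$ for every client. Our routes are walks;
shortcutting them to paths does not increase any latency.

\subsection{The $k$-vehicle minimum-latency problem}\label{kmlp}

\begin{theorem}\label{kthm}
There is a deterministic, combinatorial, polynomial-time $5.362$-approximation algorithm for
\kmlp.
\end{theorem}

We may assume that $k\le n$. Define the \emph{height} of an edge $uv$ to be
$\eta_{uv}=(d_u+d_v-c_{uv})/2$, so that $0\le\eta_{uv}\le\min\{d_u,d_v\}$. For a rooted tree
$T$ that contains a client, let
\[
\ell(T)=\frac{c(T)}k,\qquad \eta(T)=\frac1{c(T)}\sum_{e\in T}c_e\eta_e .
\]
Lemma~\ref{split} converts a tree into $k$ tours whose quality depends on these two numbers.
Lemma~\ref{ktree} finds trees for which the relevant combination of them is small.

\begin{lemma}\label{split}
Given $T$, we can sample $k$ closed walks from $r$ that cover $V(T)$, such that their average
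length has expectation at most $2\ell(T)+2\eta(T)$, and each $v\in V(T)$ is reached on one of
them at expected time at most $d_v+\ell(T)$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(T)$. Take a tour that traverses each edge of $T$ once in each direction. The
\emph{regret} of an arc $(u,v)$ is $\rho_{uv}=d_u+c_{uv}-d_v\ge0$, and
$\rho_{uv}+\rho_{vu}=2c_{uv}$. So if each arc is given length equal to its regret, the tour
becomes a circle of circumference $2k\ell$. Place $k$ marks on this circle at spacing
$2\ell$, with a uniformly random rotation. Delete the arcs that contain marks, and join both
ends of each remaining piece to $r$. This gives at most $k$ closed walks, and we add trivial
walks if needed.

An arc $(u,v)$ is deleted with probability at most $\rho_{uv}/2\ell$, and its deletion adds
$2\eta_{uv}$ to the total length. So the expected total length is at most
\[
2c(T)+\sum_{e\in T}\frac{2c_e}{2\ell}\cdot2\eta_e=2k\ell+2k\,\eta(T).
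\]
Now fix an occurrence of $v$ on the tour. Regrets telescope, so $v$ is reached at time $d_v$
plus the regret of the arcs that precede it in its piece. This regret is at most the distance
on the circle from the preceding mark to $v$, which is uniform in $[0,2\ell]$.
\end{proof}

For $q\in\{0,\ldots,n-1\}$, let $t(q)$ be the $(n-q)$-th smallest latency in a fixed optimal
solution. Then $\sum_qt(q)=\opt$. Let $C=6.462$, which satisfies
$\frac12\ln\frac C{C-2}\le\frac1{5.4}$.

\begin{lemma}\label{ktree}
For fixed $\e\in(0,1]$ and each $q$, we can find in polynomial time a rooted tree $T_q$ that
misses at most $q$ clients and satisfies
$5.4\,\ell(T_q)+2\eta(T_q)\le(1+\e)^2C\,t(q)$.
\end{lemma}

\begin{proof}
For $t>0$, keep the edges of height at most $t$, which include all edges at $r$, and give
them the costs
\[
c'_e=\frac{c_e}{Ct-2\eta_e}.
\]
Apply Theorem~\ref{main}(b) with these costs, unit rewards on the clients, and budget
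$k/5.4$. Suppose that the resulting tree $T$ contains a client. By Jensen's inequality,
\[
\frac{k\,\ell(T)}{Ct-2\eta(T)}\le c'(T)\le\frac{(1+\e)k}{5.4},
\qquad\text{and so}\qquad 5.4\,\ell(T)+2\eta(T)\le(1+\e)Ct .
\]
Now let $t\ge t(q)$, and cut off each optimal path after its last node of latency at most
$t$. An edge $e$ that is traversed during the time interval $[s,s+c_e]$ starts at distance at
most $s$ from $r$, so $\eta_e\le s$. Hence each of the $k$ truncated paths has $c'$-cost at
most $\int_0^t\frac{ds}{Ct-2s}\le\frac1{5.4}$. Together they miss at most $q$ clients, and
therefore so does $T$. We try $t=(1+\e)^i\min_{v\ne r}d_v$ for $i=0,1,\ldots$, and keep the
first tree that misses at most $q$ clients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kthm}]
Consider a sequence $n=q_0>q_1>\cdots>q_J=0$. In round $j$, apply Lemma~\ref{split} to
$T_{q_j}$ and assign the walks to the vehicles by a uniformly random permutation. The rounds
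are independent, and each vehicle performs its walks one after another. Let
$\ell_j=\ell(T_{q_j})$ and $\eta_j=\eta(T_{q_j})$. Let $U_j\le q_j$ be the number of clients
that lie in none of the first $j$ trees.

In expectation, round $j$ adds at most $d_v+\ell_j$ to the latency of each of the
$U_{j-1}-U_j$ clients $v$ that it serves, and at most $2\ell_j+2\eta_j$ to that of each of
the $U_j$ later clients. So the expected total latency is at most
\begin{equation}\label{concat}
\sum_vd_v+\sum_{j=1}^J\bigl[\ell_jU_{j-1}+(\ell_j+2\eta_j)U_j\bigr]
\ \le\ \opt+\sum_{j=1}^J\bigl[\ell_jq_{j-1}+(\ell_j+2\eta_j)q_j\bigr].
\end{equation}
We choose the sequence that minimizes the last sum by a shortest-path computation, as
in~\cite{GK98}.

To bound the minimum, let $\xi$ be uniform in $[0,1)$ and $u_j=n\cdot4.4^{\xi-j}$. Take
$q_j=\lfloor u_j\rfloor$ for $j\ge1$, stopping when this reaches $0$. Since
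$q_{j-1}\le4.4u_j$, the $j$-th term is at most
$u_j(5.4\ell_j+2\eta_j)\le(1+\e)^2C\,u_j\,t(\lfloor u_j\rfloor)$. Moreover,
\[
\E\Bigl[\sum_{j\ge1}u_j\,t(\lfloor u_j\rfloor)\Bigr]
=\frac1{\ln4.4}\int_0^nt(\lfloor u\rfloor)\,du=\frac{\opt}{\ln4.4}.
\]
As $C/\ln4.4<4.3615$, the approximation factor is below $5.362$ for a small enough constant
$\e$.

We derandomize by conditional expectations. The rotation in each round has polynomially many
distinct outcomes, and we fix one that minimizes the contribution of that round. We then fix
the permutations in order. The best choice in a round is a minimum-cost perfect matching of
walks to vehicles, because the expected delay of later clients depends only on the average
load of the vehicles.
\end{proof}

\begin{remark}\label{fast}
A weaker factor needs only part (a) of Theorem~\ref{main}. Given a node-set $N$ and a target
$p$, the binary search in~\cite[Section~4.2]{DFPS21} uses \eqref{pc} to find a distribution
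over at most two rooted trees in $N$. They have $p$ nodes in expectation, and their expected
cost is at most the cost of any collection of rooted walks in $N$ that covers $p$ nodes. Run
it with $p=n-q+1$ for each $q$ and each ball $N$ around $r$ of radius $R\in\{d_v\}_v$. If the
larger tree is also the cheaper one, use it alone. Then the cost and the number of missed
clients are not positively correlated, and all heights are at most $R$. Sample the trees
independently, and skip a round whose tree is trivial. The $j$-th term on the left of
\eqref{concat} then has expectation at most $\E[\ell_j](q_{j-1}+q_j)+2Rq_j$. For a suitable
ball, both $\E[\ell_j]$ and $R$ are at most $t(q_j)$. Repeating the proof with $5$ in place
of $4.4$ gives an expected approximation factor of $1+8/\ln5<5.971$.
\end{remark}

\subsection{The single-vehicle minimum-latency problem}\label{mlp}

\begin{theorem}\label{mthm}
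There is a deterministic polynomial-time $3.485$-approximation algorithm for \mlp.
\end{theorem}

Fix a large integer constant $m$, and let $\e=1/m$. Round all distances between distinct
nodes up to positive multiples of $\e\max_vd_v/n^2$. This preserves the triangle inequality
and increases $\opt$ by a factor of at most $1+\e$. Rescale so that this unit becomes
$m3^m+1$, and subdivide all edges into edges of length $1$. The new nodes are not clients,
and the resulting graph has polynomial size. From now on, $\opt$ refers to this instance. Let
$\gamma(t)$ be the position of a fixed optimal route at integer time $t$; the route stays at
its last client after it finishes.

Choose an integer $t_0\in[m,m3^m]$, and set $t_j=3^jt_0$ for $j\in\mathbb Z$. Let $N_j$ be
the number of clients whose optimal latency exceeds $t_j$. Note that $N_j=n$ for $j\le0$. Our
route has rounds $j=0,1,2,\ldots$, and round $j$ traverses a tree $T_j$ that imitates a part
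of $\gamma$ ending at time $t_j$. Such a tree need not contain $r$. The next lemma shows that
it suffices for consecutive trees to share a node.

\begin{lemma}\label{traverse}
Let $T$ be a tree and $a,a'\in V(T)$. There are two walks from $a$ to $a'$, each covering
$V(T)$, whose average length is $2c(T)$, and on which each node of $T$ is reached at average
time at most $c(T)$.
\end{lemma}

\begin{proof}
Let $P$ be the path from $a$ to $a'$ in $T$. The first walk $W$ goes from $a$ to $a'$, using
the edges of $P$ once and all other edges of $T$ twice. The second walk follows $P$, then $W$
in reverse, and then $P$ again. Their lengths are $2c(T)\mp c(P)$. A node reached at time $x$
on the first walk is reached by time $2c(T)-x$ on the second.
\end{proof}

We can guess only a constant number of shared nodes at a time. So we group the rounds into
\emph{blocks} $B=\{s,\ldots,s'\}$, where $s$ is a multiple of $m$ and $s'=s+m-1$, and return
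to $r$ after each block. A \emph{plan} for $B$ consists of
\begin{enumerate}[label=$\bullet$,leftmargin=*,noitemsep]
\item nodes $a_{s-1}=r,a_s,\ldots,a_{s'}$, with $a_{s'}$ at distance at most $t_{s'}$ from
$r$;
\item positive numbers $\ell_s=t_s,\ \ell_{s+1},\ldots,\ell_{s'}$; and
\item for each $j\in B$, a tree $T_j$ that contains $a_{j-1}$ and $a_j$ and has cost at most
$(1+\e)\ell_j$.
\end{enumerate}
Let $U_j$ be the number of clients in none of $T_s,\ldots,T_j$, and put
$\ell_{s'+1}=t_{s'+1}$. The cost of the plan is
\[
\cost(B)=\sum_{j\in B}(\ell_j+\ell_{j+1})U_j+t_{s'}U_{s'} .
\]

\begin{lemma}\label{block}
Let $\kappa=620.08/162$. For each block $B$, we can find in polynomial time a plan with
\[
\cost(B)\le\kappa\sum_{j\in B}t_jN_j+4\,(t_sN_s+t_{s'-1}N_{s'-1}).
\]
\end{lemma}

For comparison, imitating a full prefix of $\gamma$ in every round gives $4$ in place of
$\kappa\approx3.828$. We first deduce the theorem from this lemma.

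\begin{proof}[Proof of Theorem~\ref{mthm}]
Compute plans up to the first block in which $t_s$ is at least $n$ times the largest
distance. In that block all $N_j$ are $0$, so its plan has cost $0$ and covers every client.
Execute the plans in order. In round $j$, go from $a_{j-1}$ to $a_j$ along one of the two
walks of Lemma~\ref{traverse} for $T_j$. Suppose that $u'$ clients are unserved before the
round and $u$ after it. Then the better of the two walks adds at most
$c(T_j)(u'-u)+2c(T_j)u=c(T_j)(u'+u)$ to the total latency. The return to $r$ after a block
adds at most $t_{s'}U_{s'}$. So the total latency is at most
$(1+\e)\bigl(t_0n+\sum_B\cost(B)\bigr)$. Since $t_0n\le\kappa\sum_{j<0}t_jN_j$,
Lemma~\ref{block} bounds this by
\[
(1+\e)\Bigl(\kappa\sum_{j\in\mathbb Z}t_jN_j
+4\sum_{j\equiv0,-2\ (\mathrm{mod}\ m)}t_jN_j\Bigr).
\]
We try all values of $t_0$. For the analysis, let $t_0=\lceil x\rceil$, where $x=m3^{m\xi}$
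and $\xi$ is uniform in $[0,1)$. Then $x\le t_0\le(1+\e)x$. Fix a residue class modulo $m$. A
client of optimal latency $\tau$ contributes at most $(1+\e)\sum_{j:\,x3^j<\tau}x3^j$ to the
sum of $t_jN_j$ over this class, where $j$ ranges over the class. The expectation of this
contribution is at most $(1+\e)\tau/(m\ln3)$. So some $t_0$ gives total latency at most
$(1+\e)^2(\kappa+8\e)\opt/\ln3$. The initial rounding loses another factor $1+\e$. As
$\kappa/\ln3<3.4841$, a large enough $m$ proves the theorem.
\end{proof}

\paragraph{An LP for one block.}
It remains to prove Lemma~\ref{block}. We guess $a_j=\gamma(t_j)$ and $N_j$ for all $j\in B$.
There are polynomially many guesses. We discard those for which the procedure below fails to
produce a plan, and we analyze the correct one.

For $j\in B$ and $K\in\{2,3,\infty\}$, let $I_{j,K}$ be the time interval $[t_{j-K},t_j]$ if
$j-K\ge s$, and $[0,t_j]$ otherwise. Let $\ell_{j,K}$ be its length. Let $\T_{j,K}$ be the
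family of trees that contain $a_{j-1}$ and $a_j$ and cost at most $(1+\e)\ell_{j,K}$. The
variable $z_{v,j}$ represents the extent to which client $v$ is unvisited at time $t_j$. We
use the convention that $z_{v,i}=1$ for all $i<s$, including $i=-\infty$. Consider the system
\begin{gather}
x^{j,K}\ge0,\qquad\sum_{T\in\T_{j,K}}x^{j,K}_T=1,\qquad
\sum_{T\in\T_{j,K}:\,v\in V(T)}x^{j,K}_T\ge z_{v,j-K}-z_{v,j}\qquad\forall j,K,v,\label{cover}\\
1\ge z_{v,s}\ge\cdots\ge z_{v,s'}\ge0\quad\forall v,\qquad\qquad
\sum_vz_{v,j}\le N_j\quad\forall j\in B.\label{zpoly}
\end{gather}

\begin{lemma}\label{solve}
For the correct guess, we can find a solution to \eqref{cover}--\eqref{zpoly} with polynomial
support in polynomial time.
\end{lemma}

\begin{proof}
Let $z^*_{v,j}$, for $j\in B$, indicate that the optimal latency of $v$ exceeds $t_j$. Then
$z^*$ satisfies \eqref{zpoly}. Let $W_{j,K}=\{v:z^*_{v,j-K}-z^*_{v,j}=1\}$. During $I_{j,K}$,
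the route $\gamma$ visits $a_{j-1}$, $a_j$, and all of $W_{j,K}$. This part of $\gamma$
splits into two walks from $a_{j-1}$ of total length at most $\ell_{j,K}$. Given client
rewards $\beta\ge0$, apply Theorem~\ref{main}(b) with root $a_{j-1}$, budget $\ell_{j,K}$,
and an extra reward larger than $\sum_v\beta_v$ at $a_j$. This yields a tree
\begin{equation}\label{oracle}
T\in\T_{j,K}\quad\text{with}\quad\beta(T)\ge\beta(W_{j,K}).
\end{equation}

By Farkas' lemma, if the system restricted to subfamilies $\T'_{j,K}\sse\T_{j,K}$ is
infeasible, then there are numbers $\alpha_{j,K}$ and vectors $\beta^{j,K}\ge0$ such that
\begin{alignat*}{2}
\beta^{j,K}(T)&\le\alpha_{j,K}&&\text{for all $j,K$ and }T\in\T'_{j,K},\\
1+\sum_{j,K}\alpha_{j,K}&\le\sum_{j,K,v}\beta^{j,K}_v(z_{v,j-K}-z_{v,j})\qquad
&&\text{for all vertices $z$ of \eqref{zpoly}}.
\end{alignat*}
Run the ellipsoid method on these inequalities for the full families. At a query point with
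$\beta\ge0$, check the second kind of inequality by linear programming, and check the first
kind for the trees $T_{j,K}$ given by \eqref{oracle}. We always find a violated inequality,
since otherwise
\[
1+\sum_{j,K}\alpha_{j,K}\le\sum_{j,K}\beta^{j,K}(W_{j,K})
\le\sum_{j,K}\beta^{j,K}(T_{j,K})\le\sum_{j,K}\alpha_{j,K}.
\]
All the inequalities have polynomial encoding length. So in polynomial time, the ellipsoid
method~\cite{GLS88} generates a set of them that has no solution. The restriction of
\eqref{cover}--\eqref{zpoly} to the generated trees is therefore feasible, and it has
polynomial size.
\end{proof}

\paragraph{Rounding.}
Choose a parity uniformly at random. Integers $j$ of this parity are \emph{long} and have
$K_j=\infty$. The other integers are \emph{short}; independently, they have $K_j=2$ with
probability $2/3$ and $K_j=3$ with probability $1/3$. For $j\in B$, set $\ell_j=\ell_{j,K_j}$
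and sample $T_j$ from $x^{j,K_j}$, independently. This defines a random plan.

Fix a client $v$ and write $z_j=z_{v,j}$. Given the $K_j$, constraint \eqref{cover} shows
that $v$ lies in none of $T_s,\ldots,T_j$ with probability at most
\[
P_j=\prod_{i\le j}q_i,\qquad\text{where }q_i=z_i+1-z_{i-K_i}\in[0,1].
\]
Here $q_i=1$ for $i<s$, and $q_i=z_i$ if $i$ is long or $i=s$. Let
$\hat\ell_j=(1-3^{-K_j})t_j$, which equals $\ell_j$ away from the ends of the block. The
following inequality balances the saving from short rounds against the risk of missing $v$.

\begin{lemma}\label{key}
We have $\E\bigl[\sum_{j\in B}(\hat\ell_j+\hat\ell_{j+1})P_j\bigr]\le\kappa\sum_{j\in B}t_jz_j$.
\end{lemma}

\begin{proof}
Condition on the parity, so that $P_{j-1}$ is independent of $K_j$ and $K_{j+1}$. For short
$j$, we have $\E[\hat\ell_j]=\bigl(\frac23\cdot\frac89+\frac13\cdot\frac{26}{27}\bigr)t_j
=\frac{74}{81}t_j$. Hence the $j$-th term has expectation
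\begin{alignat*}{2}
&\tfrac{t_j}{81}\cdot303\,z_j\,\E[P_{j-1}]&&\text{if $j$ is long,}\\
&\tfrac{t_j}{81}\bigl(317z_j+210(1-z_{j-2})+107(1-z_{j-3})\bigr)\E[P_{j-1}]\qquad
&&\text{if $j$ is short.}
\end{alignat*}
The second line uses $\frac23(\frac89+3)=\frac{210}{81}$ and
$\frac13(\frac{26}{27}+3)=\frac{107}{81}$. For short $j$, we have $P_{j-1}=z_{j-1}P_{j-2}$
and $t_j=3t_{j-1}$, and we charge the terms with coefficients $210$ and $107$ to the long
index $j-1$. These terms vanish if $j=s$. Averaging over the parity, the expectation in the
lemma is at most $\sum_{j\in B}t_jz_j\Phi_j/162$, where
\[
\Phi_j=317\,\E[P_{j-1}\mid j\text{ short}]
+\bigl(303+630(1-z_{j-1})+321(1-z_{j-2})\bigr)\E[P_{j-1}\mid j\text{ long}].
\]
It suffices to show that $\Phi_j\le620.08$. Let $g=1-z_{j-1}$ and $h=1-z_{j-2}$, both of
which lie in $[0,1]$.

For every short $i$, monotonicity of $z$ and the AM-GM inequality give
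\[
P_i\le q_iz_{i-1}\le(z_i+1-z_{i-1})z_{i-1}\le\Bigl(\frac{1+z_i}2\Bigr)^2.
\]
If $j$ is short, then so is $j-2$, and
\[
P_{j-1}=z_{j-1}P_{j-2}\le(1-g)(1-h/2)^2\le(1-g)(1-3h/4).
\]
If $j$ is long, then $j-1$ and $j-3$ are short, and AM-GM for three factors gives
\[
P_{j-1}=q_{j-1}z_{j-2}P_{j-3}
\le(1-h)(z_{j-1}+1-z_{j-3})\Bigl(\frac{1+z_{j-3}}2\Bigr)^2\le(1-h)(1-g/3)^3 .
\]
Since $(303+630g+321h)(1-h)\le303+630g+(18-630g)h$, we obtain
\[
\Phi_j\le317(1-g)+(303+630g)(1-g/3)^3
+h\Bigl[(18-630g)(1-g/3)^3-\tfrac{951}4(1-g)\Bigr].
\]
The bracket is nonpositive. This is clear if $g\ge1/35$, and otherwise it is at most
$18-\frac{951}4\cdot\frac{34}{35}<0$. Expanding the remaining terms,
\[
\Phi_j\le620+10g-529g^2+\tfrac{1789}9g^3-\tfrac{70}3g^4
\le620+10g-330g^2\le620+\tfrac5{66}<620.08.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{block}]
Client $v$ contributes at most
$\E\bigl[\sum_{j\in B}(\ell_j+\ell_{j+1})P_j+t_{s'}P_{s'}\bigr]$ to the expected cost of the
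random plan. We have $\ell_j=\hat\ell_j$ unless $j\in\{s,s+1,s+2,s'+1\}$, and in these cases
$\ell_j-\hat\ell_j\le t_j/9$. Also, $P_j\le z_s$ for all $j\in B$, and $P_{s'}\le z_{s'-1}$
because one of $s'-1$ and $s'$ is long. So the contribution of $v$ exceeds the expectation in
Lemma~\ref{key} by at most
\[
\frac{t_s+2t_{s+1}+2t_{s+2}}9\,z_s+\Bigl(\frac{t_{s'+1}}9+t_{s'}\Bigr)z_{s'-1}
\le4\,(t_sz_s+t_{s'-1}z_{s'-1}).
\]
Summing over the clients and using \eqref{zpoly} gives the required bound in expectation. A
block has a constant number of rounds, and each distribution has polynomial support. So we
can enumerate all outcomes, for all guesses, and return the cheapest plan.
\end{proof}

\end{document}
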